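\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{Method}{Method}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\def\case#1{\par\smallskip\noindent{\bf Case #1.}}

\begin{document}

\title[Homology sphere links and complete intersections]
{Homology sphere links which carry no complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that there are integral homology spheres which are links of
  normal complex surface singularities but not of complete
  intersections. They include all those with two-node splice diagram
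  $(p,q,1;2,3,s)$. The case $(2,3,1;2,3,37)$ answers a question of
  Neumann and Wahl. We also give an obstruction for diagrams with any
  number of nodes.
\end{abstract}
\maketitle

\section{Complete intersection links}

Let $M$ be an integral homology sphere ($\Z$HS) which is the link of a
normal complex surface singularity. It determines the minimal good
resolution graph $\Gamma$ (\cite{Ne}), a tree of rational curves $E_u$
with unimodular intersection matrix $I$. We call $M$ a \emph{complete
intersection link} if at least one normal surface singularity with
link $M$ is a complete intersection.

By the determinant of a subgraph we mean that of the corresponding
submatrix of $-I$. Denote by $\delta_u$ the valency of $u$, and by
$\ell_{uv}$ the determinant of the complement of the path from $u$ to
$v$. The $\ell_{uv}$ are the entries of $-I^{-1}$. A \emph{node} is a
vertex $v$ with $\delta_v\ge3$, and its \emph{branches} are the
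components of $\Gamma\setminus v$. The splice diagram of $M$ is
obtained by suppressing the vertices of valency $2$ and recording the
determinants of the branches at each node (\cite{EN}). It satisfies
the \emph{semigroup condition} if, for every node $v$ and every branch
$\Gamma'$ at $v$, the number $r=\det\Gamma'$ is in the semigroup
generated by the integers
$$\ell'_u=r\,\ell_{vu}/\ell_{vv}\,,$$
where $u$ runs through the leaves of $\Gamma$ in $\Gamma'$.

Every $M$ is the link of a Gorenstein singularity (\cite{PP}). If the
semigroup condition holds, then $M$ is a complete intersection link
(\cite{NW1}). Neumann and Wahl conjectured the converse (\cite{NW2},
Conjecture 1). They proved that the semigroup condition is necessary
for singularities $z^n+g(x,y)=0$, and for singularities in which the
knots of all the leaves are cut out by functions. Another family is
treated in \cite{MV}. The Gorenstein property alone does not imply the
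condition (\cite{LMN}).

These results concern special analytic structures. To show that $M$ is
not a complete intersection link one must exclude all analytic
structures, in every embedding dimension. As far as we know, this had
not been done for any $\Z$HS singularity link.

\begin{example}
  Let $M(p,q,r;p',q',s)$ be the link with splice diagram
$$
\xymatrix@R=8pt@C=36pt@M=0pt{
\circ&&&&\circ\\
&\circ\ar@{-}[ul]_(.3){p}\ar@{-}[dl]^(.3){q}
\ar@{-}[rr]^(.2){r}^(.8){s}&&
\circ\ar@{-}[ur]^(.3){p'}\ar@{-}[dr]_(.3){q'}&\\
\circ&&&&\circ}
$$
  Here $p,q,p',q'\ge2$, the weights at each node are pairwise coprime,
  and the \emph{edge determinant} $rs-pqp'q'$ is positive. It is the
  determinant of the string between the two nodes of $\Gamma$. The
  semigroup condition says that $r\in\langle p',q'\rangle$ and
  $s\in\langle p,q\rangle$. It fails for $M(2,3,1;2,3,37)$, and
  Neumann and Wahl predicted that this is not a complete intersection
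  link (\cite{NW2}, end of Section 1). The question is listed as open
  in Wahl's survey (\cite{Wa}, Section 3, Question a).
\end{example}

Our first result answers it.

\begin{theorem}\label{main}
  No $M(p,q,1;2,3,s)$ is a complete intersection link. In particular,
  $M(2,3,r;2,3,s)$ is a complete intersection link if and only if it
  satisfies the semigroup condition.
\end{theorem}

The second allows an arbitrarily complicated branch in place of the
node with leaf weights $2$ and $3$.

\begin{definition}\label{def:defective}
  Let $v$ be a node of valency $3$, two of whose branches contain no
  node of $\Gamma$ and have determinants $p<q$. Let $\Gamma'$ be the
  third branch and $r$ its determinant. We say $v$ is \emph{defective}
  if either $r=1$, or $r$ is not in the semigroup generated by the
  $\ell'_u$ for \emph{all} vertices $u$ of $\Gamma'$. We set
  $$\kappa=3r+1+\sum_{u\in\Gamma'}(\delta_u-2)\ell'_u\,.$$
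\end{definition}

The number $\kappa$ depends only on $\Gamma'$ and on the vertex by
which it is attached to $v$. It does not depend on $p$ and $q$.

\begin{theorem}\label{general}
  Let $(X,0)$ be a normal surface singularity of embedding dimension
  $e$ with $\Z$HS link, and assume that $\Gamma$ has a defective
  node. Then:
  \begin{enumerate}
  \item $p\le\kappa(e+1)^{3\kappa}$;
  \item if $X$ is a complete intersection, then $p<2^{13\kappa}$.
  \end{enumerate}
\end{theorem}

For $M(p,q,r;p',q',s)$ one has $\kappa=3r+(p'-1)(q'-1)$. If the edge
determinant is $1$, the nodes are adjacent in $\Gamma$, and the left
node is defective exactly when $r\notin\langle p',q'\rangle$. So for
these diagrams a complete intersection must satisfy the semigroup
condition at the left node once $p$ and $q$ are large.

Theorem \ref{general} also shows that \emph{the graph $\Gamma'$ of any
$\Z$HS singularity link is a branch of the graph of a $\Z$HS which is
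not a complete intersection link}. Indeed, choose a vertex $u$ of
$\Gamma'$ and large coprime $p<q$, and write $pq-1=p^*q+q^*p$ with
$p^*,q^*>0$. Join a new vertex of weight $-1-\det(\Gamma'\setminus u)$
to $u$ and to two strings with continued fractions $p/p^*$ and
$q/q^*$. The resulting graph is negative definite and unimodular, and
the new node is defective.

We do not decide the conjecture of Neumann and Wahl for arbitrary
diagrams.

\section{Two restrictions on functions of low order}

In this section we give two ways of showing that $X$ has few functions
of low order along the curve of a defective node. Method \ref{method1}
applies to any such node. Method \ref{method2} is more precise, but is
specific to the links of Theorem \ref{main}.

We fix $X$ and $v$ as in Theorem \ref{general}, and write $\OO$ for
the local ring, $\m$ for its maximal ideal and $\widetilde X$ for the
minimal good resolution. The cycle $E_v^*=\sum_u\ell_{vu}E_u$ has
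intersection $-1$ with $E_v$ and $0$ with the other curves. By
adjunction, the cycle $Z_K$ numerically equivalent to
$-K_{\widetilde X}$ has coefficient
\begin{equation}\label{eq:ZK}
  1+\sum_u(\delta_u-2)\ell_{xu}
\end{equation}
at a vertex $x$. We denote its coefficient at $v$ by $a+1$, and we set
$$A=\ell_{vv}=pqr\,.$$

Let $W$ be the normal surface obtained from $\widetilde X$ by
contracting the three branches at $v$ to points $P$, $Q$ and $y$,
where $y$ corresponds to $\Gamma'$. Let $C\subset W$ be the image of
$E_v$. In the intersection theory of \cite{Mu} we have $C^2=-1/A$. At
$P$, the pair $(W,C)$ is the quotient of $(\C^2,\{z=0\})$ by a cyclic
group of order $p$, acting diagonally on the coordinates $(x,z)$ and
freely off the origin. The same holds at $Q$ with order $q$. Thus $C$
is smooth except possibly at $y$, where it has one branch. We choose a
coordinate $\theta$ on $E_v\cong\mathbb P^1$ with zero at $P$ and pole
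at $Q$.

Let $\nu$ be the order of vanishing along $C$, and put
$F_k=\{g\in\OO:\nu(g)\ge k\}$. We call $k$ a \emph{value} if $F_k\ne
F_{k+1}$. For a $2$-form, $\nu$ will denote the order \emph{plus
one}. If $X$ is Gorenstein, a generator $\omega$ of its canonical
module has divisor $-Z_K$, so $\nu(\omega)=-a$.

Recall that the local analytic class group of a normal surface
singularity with rational homology sphere link is an extension of the
first homology of the link by the vector space $H^1(\OO)$ of a
resolution (\cite{Mu}). Hence, if $C$ is $\Q$-Cartier at $y$, then
$rC$ is Cartier there.

\begin{lemma}\label{le:singular}
  If $C$ is $\Q$-Cartier at $y$, then $C$ is singular at $y$.
\end{lemma}
\begin{proof}
  Suppose $C$ is smooth at $y$. If $r=1$, then $C$ is Cartier, so $W$
  is smooth at $y$. Then $\Gamma'$ arises by blowing up points, and the
  total transform of $C$ has normal crossings at every stage. The last
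  curve is a $(-1)$-curve of valency at most $2$ in $\Gamma$,
  contradicting minimality.

  If $r>1$, extend a local coordinate of $C$ to a function on
  $(W,y)$. Its zero divisor has intersection number $1$ with $C$. If
  its strict transform has local intersection number $n_u$ with $E_u$,
  this says that $1=n_v+\sum_{u\in\Gamma'}n_u\ell'_u/r$. The sum is
  positive, so $n_v=0$ and $r=\sum n_u\ell'_u$. This contradicts
  Definition \ref{def:defective}.
\end{proof}

\begin{Method}[Expanding in a root of a function]\label{method1}
  Suppose $f\in\m$ has value $k<pq$. Write its divisor on $W$ as
  $kC+D_f$. Then $D_f\cdot C=k/A<1/r$. Local intersection numbers at
  points other than $P$ and $Q$ lie in $\frac1r\Z$, so $D_f$ meets $C$
  only at $P$ and $Q$. Let $\alpha\in\frac1p\Z$ and
  $\beta\in\frac1q\Z$ be the local intersection numbers there. Then
  $k=A(\alpha+\beta)$, so $r$ divides $k$.

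  Near any point of $C^\circ=C\setminus\{P,Q,y\}$ there are coordinates
  $(\xi,t)$ with $f=t^k$. Continuation along loops in $C^\circ$
  multiplies $t$ by roots of unity, which form a group whose order $m$
  divides $k$. For $g\in\OO$ we expand
  $$g=\sum_{j\ge0}g_j(\xi)\,t^j,$$
  and denote by $l=l(g)\le\infty$ the first index for which $g_l$ is
  not constant.
\end{Method}

\begin{lemma}\label{le:expansion}
  In this situation:
  \begin{enumerate}
  \item $p\alpha m/k$ and $q\beta m/k$ are integers, and $m\ge pr$;
  \item $\nu(df\wedge dg)=k+l$, and $g_j=0$ whenever $j<l$ and
    $m\nmid j$;
  \item $k+l\ge pq$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) On the local cover at $P$ we have $f=z^kf_1(x,z)$, where
  $f_1(x,0)$ has order $p\alpha$. A loop around $x=0$ multiplies $t$
  by $\exp(2\pi i\,p\alpha/k)$, so $p\alpha m/k\in\Z$. The same
  argument applies at $Q$. Therefore $m/A=\alpha m/k+\beta m/k\ge1/q$.

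  (2) We have $df\wedge dg=kt^{k-1}\sum g_j'(\xi)t^j\,dt\wedge
  d\xi$. This gives the formula, and shows that $l$ is the same at all
  points of $C^\circ$. For $j\le l$, the function $g_j$ is the
  restriction to $C$ of $(g-\sum_{i<j}g_it^i)/t^j$. So it depends only
  on the choice of $t$, and replacing $t$ by $\zeta t$ multiplies it by
  $\zeta^{-j}$. A constant is unchanged by continuation, so for $j<l$
  either $g_j=0$ or $m$ divides $j$.

  (3) We may assume $l<\infty$. Then $\psi=g_l^k$ is a non-constant,
  single-valued holomorphic function on $C^\circ$. We will count its
  zeros and poles.

  The form $df\wedge dg$ is holomorphic on the local cover at $P$. Its
  term of lowest order in $z$ is
  $$k\,f_1(x,0)^{(k+l)/k}\,\frac{dg_l}{dx}\;z^{k+l-1}\,dz\wedge dx\,.$$
  Thus $dg_l/dx=O(|x|^{-p\alpha(k+l)/k})$, and integration on sectors
  gives the same bound for $g_l$. Since $x^p$ is a coordinate on $C$,
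  the function $\psi$ is meromorphic at $P$, with a pole of order at
  most $\alpha(k+l)$. At $Q$ the bound is $\beta(k+l)$.

  Near $y$ the divisor of $f$ is $kC$. Hence $rC$ has a local equation
  $\sigma$, which we can choose so that $f=\sigma^{k/r}$. We take
  $t^r=\sigma$. A loop around $y$ multiplies $t$ by $\exp(2\pi
  i\,\ell_{vu}/A)$, where $u\in\Gamma'$ is adjacent to $v$. The three
  numbers $\ell_{vu}/A$ for the neighbours of $v$ lie in $\frac1p\Z$,
  $\frac1q\Z$ and $\frac1r\Z$, and their sum is $-1/A$ modulo $\Z$
  because $E_v^*\cdot E_v=-1$. So the third has denominator exactly
  $r$, and $r$ divides $m$. By (2),
  $$\eta=g-\sum_{j<l}g_j\sigma^{j/r}$$
  is a holomorphic function on $(W,y)$. By normality, so is
  $\eta^r/\sigma^l$. Its restriction to $C$ is $g_l^r$. Thus $\psi$ is
  the $(k/r)$-th power of an element of $\OO_{C,y}$.

  It follows that $\psi$ is a rational function on $E_v$ with at most
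  $(k+l)k/A$ poles, and that any zero outside $\{P,Q\}$ has order at
  least $k/r$. If there is such a zero, then $k+l\ge A/r=pq$. If there
  is none, then $\psi$ is a constant multiple of $\theta^n$ with
  $n\ne0$. Then $\psi-\psi(y)\in\OO_{C,y}$ is a local coordinate on
  $E_v$, so $C$ is smooth at $y$. This contradicts Lemma
  \ref{le:singular}.
\end{proof}

\begin{Method}[Using line bundles on a cuspidal curve]\label{method2}
  Now let $M=M(p,q,1;2,3,s)$ with $p<q$, and let $v$ be the left
  node. By \eqref{eq:ZK},
  $$A=pq,\qquad a=2pq-p-q\,.$$
  We set $d=\gcd(p-1,q-1)$ and $m_0=a/d$.

  We will compare the quotients $F_k/F_{k+1}$ with sections of line
  bundles on $C$, as is done for star-shaped graphs in \cite{TW}. The
  singularity of $C$ is found from its Milnor fibre by the formula
  $\mu=2\delta$ of \cite{BG} for an irreducible curve germ. The use of
  this formula to show that certain functions cannot exist on the same
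  singularity comes from \cite{NW2}, \cite{NP} and \cite{NNP}.
\end{Method}

\begin{lemma}\label{le:values}
  Assume that $X$ is Gorenstein with this link, and that $C$ is Cartier
  at $y$.
  \begin{enumerate}
  \item Each value $k<A$ is a multiple of $m_0$, and $\dim
    F_k/F_{k+1}=1$. A function in $\m$ with this value has
    $p\alpha=k(p-1)/a$ and $q\beta=k(q-1)/a$.
  \item Every integer $k\ge a$ is a value.
  \item At most $\lceil d/2\rceil-1$ elements of $A+\langle
    p,q\rangle$ are not values.
  \item If $X$ is a complete intersection, then $2^{e-3}\le k$ for
    every value $k>0$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  A local equation of $C$ at $y$ has multiplicity $\ell'_u$ along
  $E_u$. Its Milnor fibre therefore has Euler characteristic
  $$\sum_{u\in\Gamma'}(2-\delta_u)\ell'_u=-6+3+2=-1\,.$$
  By \cite{BG}, $(C,y)$ has $\delta$-invariant $1$. So it is an
  ordinary cusp, and $C$ has arithmetic genus $1$.

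  The sheaf $L_k=\OO_W(-kC)/\OO_W(-(k+1)C)$ is a line bundle on $C$,
  and $F_k/F_{k+1}\subset H^0(L_k)$. At $P$ it is generated by an
  invariant monomial $z^kx^i$ with $0\le i<p$. Let $j$, with $0\le
  j<q$, be the corresponding exponent at $Q$. The natural map
  $L_k^{\otimes A}\to L_{kA}$ vanishes to order $iq$ at $P$, to order
  $jp$ at $Q$, and nowhere else. As $\deg L_{kA}=k$, we get
  \begin{equation}\label{eq:degree}
    k=A\deg L_k+iq+jp\,.
  \end{equation}
  This determines $i$, $j$ and $\deg L_k$. The degree is positive
  exactly when $k\in A+\langle p,q\rangle$, which includes all
  $k>a$. It is non-negative for $k\ge A$. In particular $H^1(L_k)=0$
  for $k>a$, and the theorem on formal functions gives
  \begin{equation}\label{eq:vanishing}
    H^1(W,\OO_W(-kC))=0\quad\text{for }k>a\,.
  \end{equation}
  Hence $F_k/F_{k+1}=H^0(L_k)$ for $k\ge a$.

  The form $\omega$ identifies $\omega_W$ with $\OO_W(-(a+1)C)$. The
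  dualizing sheaf of the curve $nC$ is $\omega_W(nC)/\omega_W$, so
  $\omega_C\cong L_a$ and $\omega_{(a+1)C}\cong\OO_{(a+1)C}$. Thus
  $L_a$ is trivial, which proves (2). Moreover the map
  \begin{equation}\label{eq:survives}
    H^1(L_a)\longrightarrow H^1(\OO_{(a+1)C})
  \end{equation}
  is non-zero, since it is dual to the restriction
  $H^0(\OO_{(a+1)C})\to H^0(\OO_C)$.

  Suppose $L_k$ is trivial, and let $s_k$ and $s_a$ be generators of
  $L_k$ and $L_a$. The rational function $s_k^a/s_a^k$ is a unit on
  $C\setminus\{P,Q\}$. So it is a constant multiple of a power of
  $\theta$, and it has zero derivative at the cusp. It is therefore
  constant. The exponents for $L_a$ are $p-1$ and $q-1$, so
  $$i=k(p-1)/a,\qquad j=k(q-1)/a\,.$$
  In particular $m_0$ divides $k$. If $k<A$ is a value, then $L_k$ has
  a non-zero section and degree at most $0$, so it is trivial. This
  proves (1).

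  For (3), put $\mathcal F=\OO_W(-AC)/\OO_W(-(a+1)C)$. By
  \eqref{eq:vanishing} we have $H^0(\mathcal F)=F_A/F_{a+1}$, so
  additivity of the Euler characteristic gives
  $$\sum_{k=A}^a\bigl(h^0(L_k)-\dim F_k/F_{k+1}\bigr)
  =\sum_{k=A}^ah^1(L_k)-h^1(\mathcal F)\,.$$
  The sum on the right counts trivial bundles. It is at most $\lceil
  d/2\rceil$, since $dm_0=a<2A$. The map \eqref{eq:survives} factors
  through $H^1(\mathcal F)$, so $h^1(\mathcal F)\ge1$. All terms on the
  left are non-negative, and each element of $A+\langle p,q\rangle$
  which is not a value contributes at least $1$.

  Finally, let $\nu(f)=k>0$. The divisor $2AC$ is Cartier. The bundle
  $L_{2A}$ has degree $2$, so it has no base points, and its sections
  lift to $F_{2A}$. Hence there is a $g$ of value $2A$ whose strict
  transform $D_g$ misses $D_f\cap C$. Then
  $$\dim\OO/(f,g)=kC\cdot D_g=2k\,,$$
  so $X$ has multiplicity at most $2k$. A complete intersection is
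  given by $e-2$ equations of order at least $2$, so its multiplicity
  is at least $2^{e-2}$. This proves (4).
\end{proof}

\begin{example}[The link $M(2,3,1;2,3,37)$]
  Here $\Gamma'$ consists of a $(-1)$-curve meeting a $(-2)$-curve and
  a $(-3)$-curve. So $W$ is smooth at $y$ and $C$ is Cartier there. We
  have $A=6$, $a=m_0=7$ and $d=1$. By Lemma \ref{le:values}, the values
  of any Gorenstein singularity with this link are
  $0,6,7,8,\dots$. Since $\m^2\subset F_{12}$, functions with values
  $6,\dots,11$ are independent in $\m/\m^2$, so $e\ge6$. A complete
  intersection would have $2^{e-3}\le6$. Thus $M(2,3,1;2,3,37)$ is not
  a complete intersection link.
\end{example}

\section{Proof of Theorem \ref{main}}

The second assertion follows from the first and \cite{NW1}, since $1$
is the only positive integer missing from $\langle2,3\rangle$. So
suppose that $X$ is a complete intersection with link
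$M(p,q,1;2,3,s)$, where $p<q$. We first check that Lemma
\ref{le:values} applies, and then contradict its part (4).

\subsection{The curve $C$ is Cartier at $y$}

Write the edge determinant as $s-6pq=6n+\epsilon$ with
$\epsilon\in\{1,5\}$. The branch $\Gamma'$ is unimodular and
star-shaped, with legs of determinants $2$, $3$ and $6n+\epsilon$. So
it is the standard graph of the Brieskorn sphere
$\Sigma(2,3,6n+\epsilon)$. Read from the centre, its third leg
consists of the first $n$ terms of $-7,-2,-2,\dots$ if $\epsilon=1$,
and of the first $n+4$ terms of $-2,-2,-2,-2,-3,-2,-2,\dots$ if
$\epsilon=5$.

Call the last $n$ curves of this leg $E_1,\dots,E_n$, and put
$E_{n+1}=E_v$. For $0\le i\le n$, let $\Gamma_i$ be $\Gamma'$ with
$E_{i+1},\dots,E_n$ removed. It is the graph of
$\Sigma(2,3,6i+\epsilon)$, so it is unimodular. Let
$U_i\subset\widetilde X$ be a small neighbourhood of its curves, $Y_i$
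the germ obtained by contracting them, and $C_i\subset Y_i$ the image
of $E_{i+1}\cap U_i$. Then $(Y_n,C_n)$ is the germ of $(W,C)$ at $y$,
and $Y_0$ is smooth or of type $E_8$.

Taking total transforms identifies the class group of $Y_i$ with the
vector space $H^1(\OO_{U_i})$, of dimension $p_g(Y_i)$. Restriction
$H^1(\OO_{U_n})\to H^1(\OO_{U_i})$ is onto, and it sends the class of
$C_n$ to a multiple of the class of $C_i$. Take the least $i$ for
which it is an isomorphism. It suffices to show that $C_i$ has class
zero. If $i=0$, this is clear.

If $i>0$, then $p_g(Y_{i-1})<p_g(Y_i)$. By \cite{La}, $p_g(Y_i)$ is
the dimension of the space of holomorphic $2$-forms on the punctured
germ, modulo those which are holomorphic on $U_i$. So one of these
forms, say $\omega'$, has a pole along $E_i$. Its divisor is
$-Z_K(\Gamma_i)+B^*$, where $B^*$ is the total transform of an
effective divisor $B$ on $Y_i$. Applying \eqref{eq:ZK} to $\Gamma_i$,
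we find that the coefficient of $E_i$ in $Z_K(\Gamma_i)$ is
$$1+(6-3-2)-\det\Gamma_{i-1}=1\,.$$
If $B\ne0$, then $E_i$ has a positive integer coefficient in $B^*$ and
there is no pole. So $B=0$.

The divisor of $\omega'/\omega$ on $Y_i$ is therefore $bC_i$, where
$b$ is the coefficient of $E_{i+1}$ in $Z_K=Z_K(\Gamma)$. In
\eqref{eq:ZK}, each node of $\Gamma$ together with its two leaves
contributes positively to $b$, since $\frac1p+\frac1q<1$ and
$\frac12+\frac13<1$. Thus $b>0$. The class of $C_i$ is then a torsion
element of a vector space, so it is zero.

\subsection{Lower bounds for the embedding dimension}

Let $k$ be the least positive value, and choose $f$ with
$\nu(f)=k$. Then $f\notin\m^2$. We will show that
\begin{equation}\label{eq:goal}
  2^{e-3}>k\,,
\end{equation}
which contradicts Lemma \ref{le:values}(4).

Write $p=1+dp_0$ and $q=1+dq_0$, so that $p_0<q_0$ are coprime, and
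put $c=p_0q_0\ge2$. Then $m_0=p_0q+q_0p=p_0+q_0+2dc$, and hence
\begin{equation}\label{eq:m0}
  m_0>2q,\qquad m_0>3p,\qquad m_0^2\ge4cA,\qquad m_0\le(2d+2)c\,.
\end{equation}
In particular $m_0>p+q$. By Lemma \ref{le:values}(1) there are three
cases.

\subsubsection{\bf First case: $k\ge A$}

Here $\m^2\subset F_{2A}$, so $e$ is at least the number of values in
$[A,2A)$. The semigroup $\langle p,q\rangle$ has $(p+1)(q+1)/2-1$
elements less than $A$. After adding $A$, at most
$(d-1)/2\le(p-2)/2$ of them fail to be values. The number $a$ is one
more value in this interval. So
$$e\ge\frac{(p+1)(q+1)-(p-2)}2=\frac{A+q+3}2\ge\frac A2+3\,.$$
As $A\ge6$, we get $2^{e-3}\ge2^{A/2}>2A-5\ge a\ge k$.

\subsubsection{\bf Second case: $k=m_0<A$}

By Lemma \ref{le:values}(1) we have $\m=(f)+F_A$, so
$\m^2\subset(f)+F_{2A}$. The values $a+1,\dots,2A-1$ represent $p+q-1$
distinct non-zero classes modulo $k$. For each of these classes,
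choose a function with the least value in the class. A non-trivial
linear combination of them has a value less than $2A$ which is not the
sum of $k$ and a value. So it is not in $(f)+F_{2A}$.

Together with $f$, these functions are therefore independent in
$\m/\m^2$, and $e\ge p+q$. Since $m_0<A<a$ we have $d\ge2$, so $p\ge3$
and $q\ge5$. Thus $2^{e-3}\ge2^{p-1}2^{q-2}>pq>k$.

\subsubsection{\bf Third case: $k=hm_0<A$ with $h\ge2$}

Let $S(\lambda)$ be the number of elements of $\langle p,q\rangle$
less than $\lambda$. An element less than $A$ has only one expression
$iq+jp$ with $i,j\ge0$. So for $0\le\lambda\le A$,
\begin{equation}\label{eq:S}
  S(\lambda)\ge\frac1p\sum_{i\ge0}\max(\lambda-iq,0)
  \ge\frac{\lambda(\lambda+q)}{2A}\,.
\end{equation}

Now let $n$ be the number of multiples of $m_0$ in $[k,A)$. Since
$A=dm_0/2+(p+q)/2$ and $p+q<m_0$, we have $n=\lfloor
d/2\rfloor-h+1$. Hence $d\le2(n+h)-1$, so at most $n+h-1$ elements of
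$A+\langle p,q\rangle$ are not values. We also get
\begin{equation}\label{eq:k}
  k\le4ch(n+h),\qquad A-k\ge(n-1)m_0+\frac{p+q}2\,.
\end{equation}

\case{1} $n<2h$. Choose functions $f_1,\dots,f_{n'}$ giving a basis of
$\m/F_A$, so $n'\le n$. Since $\m F_A\subset F_{A+k}$, the image of
$\m^2$ in $\m/F_{A+k}$ is spanned by the $n'(n'+1)/2$ products
$f_if_j$. On the other hand, $\dim\m/F_{A+k}\ge n'+S(k)-(n+h-1)$. By
\eqref{eq:m0} and \eqref{eq:S} we have $S(k)\ge2ch^2+3h/2$. Therefore
\begin{align*}
  e&\ge2ch^2+\frac{3h}2-(n+h-1)-\frac{n(n-1)}2\\
   &\ge(2c-2)h^2+\frac{3h}2+1\ \ge\ ch^2+4\,.
\end{align*}
As $ch^2\ge8$, this gives $2^{e-3}\ge2^{ch^2+1}>12ch^2>k$.

\case{2} $n\ge2h$. Let $\mathcal N$ be the $\OO$-module generated by
the forms $df\wedge dg$ with $g\in\OO$. It is generated by $e-1$
elements, since $f\notin\m^2$. As $\dim\OO/F_A\le n+1$,
$$\dim\mathcal N/F_A\mathcal N\le(e-1)(n+1)\,.$$
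By Lemma \ref{le:expansion}, we have $\nu\ge2A$ on $F_A\mathcal N$.

For our $f$ we have $p\alpha=hp_0$ and $q\beta=hq_0$, so $m_0$ divides
$m$ by Lemma \ref{le:expansion}(1). Suppose that $\nu(g)\in A+\langle
p,q\rangle$ and $\nu(g)<2A-k$. Then $\nu(g)<a$. By \eqref{eq:degree},
the multiples $jm_0=jp_0q+jq_0p$ with $0\le j\le d$ give bundles of
degree $0$, so $\nu(g)$ is not a multiple of $m_0$. Lemma
\ref{le:expansion}(2) now gives $l(g)=\nu(g)$, and so $\nu(df\wedge
dg)=k+\nu(g)<2A$. Distinct values of this kind give independent
elements of $\mathcal N/F_A\mathcal N$. Thus
$$(e-1)(n+1)\ge S(A-k)-(n+h-1)\,.$$
By \eqref{eq:m0}, \eqref{eq:S} and \eqref{eq:k},
$$S(A-k)\ge\frac{(n-1)^2m_0^2+(n-1)m_0(p+2q)}{2A}
\ge2c(n-1)^2+4(n-1)\,.$$
Using $h\le n/2$ and $n\ge4$, we obtain
$$e-1\ge\frac{2c(n-1)^2+5n/2-3}{n+1}\ge\frac9{10}\,cn+\frac75\,.$$
Put $b=cn\ge8$. The inequality $2^{(9b-6)/10}>\frac32b^2$ holds for
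$b=8$, because $2^{3/5}>\frac32$. It then holds for all larger
integers, because $2^{9/10}>(9/8)^2$. So
$$2^{e-3}>\tfrac32c^2n^2\ge3cn^2\ge4ch(n+h)\ge k\,.$$

This proves \eqref{eq:goal} in all cases, and with it Theorem
\ref{main}.\qed

\section{Proof of Theorem \ref{general}}

We return to an arbitrary defective node. Put $T=a+2A+1$ and
$\rho=pq/3$. By \eqref{eq:ZK},
\begin{equation}\label{eq:T}
  a<T=pq(\kappa-1)-r(p+q)+1<pq\kappa\,.
\end{equation}
We will estimate $\dim\OO/F_T$ from below and from above.

\subsection{The lower bound}

\begin{lemma}\label{le:many}
  We have $\dim\OO/F_T\ge A$ and $\dim F_T/F_{T+1}\ge2$. Also $T\ge A$.
\end{lemma}
\begin{proof}
  We use the local vanishing theorem (\cite{Sa}): a line bundle $L$ on
  $\widetilde X$ has $H^1(L)=0$ if $L-K_{\widetilde X}$ is numerically
  the sum of a nef $\Q$-divisor and an exceptional $\Q$-divisor with
  coefficients in $[0,1)$.

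  For an integer $j>A$, let $D=\lfloor(j/A)E_v^*\rfloor$. Since
  $-E_v^*$ is nef, the theorem applies to
  $\OO_{\widetilde X}(-Z_K-D)$. So every section of
  $\OO_{E_v}(-Z_K-D+E_v)$ lifts to $\widetilde X$. A non-zero section
  lifts to a function of value $a+j$, which belongs to $\OO$ by
  normality. The fractional part of $(j/A)E_v^*$ does not contain
  $E_v$, so this bundle on $E_v$ has degree $-2-D\cdot E_v\ge
  j/A-2$. Hence
  $$\dim F_{a+j}/F_{a+j+1}\ge\lceil j/A\rceil-1\,.$$
  Taking $A<j\le2A+1$ gives the first two assertions. The last holds
  because $T-A$ is a value.
\end{proof}

\subsection{The upper bound}

Coordinates $(\xi,t)$ at a point of $C^\circ$, with $C=\{t=0\}$, embed
$\OO$ in $\Lambda=\C[[\xi,t]]$. The valuation $\nu$ becomes the order
in $t$.

\begin{lemma}\label{le:few}
  For suitable coordinates there are $\tau,\eta_1,\dots,\eta_N\in
  \Lambda$, with
  $$\nu(\tau)\ge pr,\qquad \nu(\eta_i)\ge\rho,\qquad N\le e\,,$$
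  such that each element of $\OO$ is a formal power series in
  $\tau,\eta_1,\dots,\eta_N$. If $X$ is a complete intersection, one
  can also arrange that $N\le9\kappa+1$.
\end{lemma}
\begin{proof}
  Let $k$ be the least positive value, and choose generators
  $z_1,\dots,z_e$ of $\m$ with $\nu(z_1)=k$. If $X$ is a complete
  intersection, let $\Phi_1,\dots,\Phi_{e-2}$ be its equations, and let
  $\Delta_{ij}\in\m^{e-2}$ be the Jacobian minor which omits the
  columns $i$ and $j$. For the usual generator $\omega$ one has
  $dz_i\wedge dz_j=\pm\Delta_{ij}\,\omega$, so
  \begin{equation}\label{eq:minor}
    \nu(\Delta_{ij})=a+\nu(dz_i\wedge dz_j)\,.
  \end{equation}
  By Lemma \ref{le:many} we can choose $g,\tilde g\in F_T$ which are
  independent modulo $F_{T+1}$. Note that $(a+2T)/\rho<9\kappa$ by
  \eqref{eq:T}.

  \case{1} $k\ge\rho$. Take $\tau=0$ and $\eta_i=z_i$. The leading
  coefficients of $g$ and $\tilde g$ are not proportional, so
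  $\nu(dg\wedge d\tilde g)=2T$. Hence $\nu(dz_i\wedge dz_j)\le2T$ for
  some $i,j$. For a complete intersection, \eqref{eq:minor} gives
  $(e-2)\rho\le a+2T$, so $e\le9\kappa+1$.

  \case{2} $k<\rho$. Apply Method \ref{method1} to $f=z_1$, and put
  $\tau=t^m$. By Lemma \ref{le:expansion}, $m\ge pr$ and
  $$z_1=\tau^{k/m},\qquad z_{i+1}=\varphi_i(\tau)+\eta_i
  \quad(1\le i\le e-1)\,,$$
  where the $\varphi_i$ are polynomials without constant term and
  $\nu(\eta_i)\ge pq-k>2\rho$. This proves the first assertion.

  Assume now that $X$ is a complete intersection. We will eliminate
  most of the $\eta_i$, by the rescaling used in Tougeron's implicit
  function theorem (\cite{To}). Define series in
  $\C[[\tau,Y_1,\dots,Y_{e-1}]]$ by
  $$\Psi_j(\tau,Y)=\Phi_j\bigl(\tau^{k/m},\varphi_1(\tau)+Y_1,\dots,
  \varphi_{e-1}(\tau)+Y_{e-1}\bigr)\,.$$
  Then $\Psi_j(\tau,\eta)=0$, and the maximal minors of
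  $J=(\partial\Psi_j/\partial Y_i)(\tau,\eta)$ are
  $\Delta_{12},\dots,\Delta_{1e}$. One of $g,\tilde g$, say $g$, has
  non-constant leading coefficient, so $\nu(df\wedge dg)=k+T\le2T$. By
  \eqref{eq:minor}, some maximal minor of $J$ has order at most $a+2T$.

  By invertible $\C[[\tau]]$-linear changes of the $\Psi_j$ and of the
  $Y_i$, and correspondingly of the $\eta_i$, put the part which is
  linear in $Y$ into Smith normal form:
  $$\Psi_j=c_j(\tau)+\tau^{n_j}Y_j+R_j(\tau,Y),\qquad R_j\in(Y)^2.$$
  Here $n_j=\infty$ is allowed. These changes preserve the bound
  $\nu(\eta_i)>2\rho$ and the ideal of maximal minors of $J$.

  Let $n=\lfloor\rho/m\rfloor$, and let $b$ be the number of indices
  $j$ with $n_j>n$. For such $j$, all entries in the $j$-th row of $J$
  have order greater than $\rho$. So $b\rho\le a+2T$, and
  $b<9\kappa$.

  Put $\eta'_i=\eta_i/\tau^n$, so that $\nu(\eta'_i)>\rho$. For each of
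  the $e-2-b$ indices with $n_j\le n$, the point $Y=\eta'$ satisfies
  $$\tau^{-n-n_j}c_j(\tau)+Y_j+\tau^{-n-n_j}R_j(\tau,\tau^nY)=0\,.$$
  The last term belongs to $(Y)^2\subset\C[[\tau,Y]]$. Substituting
  $Y=\eta'$ then shows that the first term belongs to
  $\tau\C[[\tau]]$. By the formal implicit function theorem, these
  equations express the corresponding $\eta'_j$ as power series in
  $\tau$ and the other $b+1$ elements $\eta'_i$. All the $z_i$ are
  therefore power series in $\tau$ and these $b+1$ elements, as
  required.
\end{proof}

\subsection{Comparing the bounds}

The space $\OO/F_T$ embeds in $\Lambda/t^T\Lambda$. By Lemma
\ref{le:few} and \eqref{eq:T}, its image lies in the span of the
monomials
$$\tau^i\eta_1^{\gamma_1}\cdots\eta_N^{\gamma_N},\qquad
0\le i<q\kappa,\quad\gamma_1+\dots+\gamma_N<3\kappa\,.$$
Since $\dim\OO/F_T\ge pqr$ by Lemma \ref{le:many}, we obtain
$$p\le\kappa\binom{N+3\kappa-1}{N}\,.$$
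The binomial coefficient is at most $(N+1)^{3\kappa}\le
(e+1)^{3\kappa}$, which proves (1). For a complete intersection it is
at most $2^{N+3\kappa-1}\le2^{12\kappa}$. So
$p\le\kappa\,2^{12\kappa}<2^{13\kappa}$, which proves (2).\qed

\end{document}
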